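\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\def\Q{{\mathbb Q}} \def\Z{{\mathbb Z}} \def\C{{\mathbb C}}
\def\K{{\mathbb K}} \def\P{{\mathbb P}} \def\G{{\mathcal G}}
\def\M{\overline{M}} \def\eps{\varepsilon}
\def\st{{\rm st}} \def\ev{{\rm ev}} \def\str{{\rm str}}
\newtheorem{prop}{Proposition}[section]
\newtheorem{dfn}[prop]{Definition}
\newtheorem{theo}[prop]{Theorem}
\newtheorem{rem}[prop]{Remark}
\newtheorem{coro}[prop]{Corollary}
\newenvironment{pf}{\noindent{\em Proof.}}{\hfill$\Box$\medskip}

\title{\sc Stringy Gromov--Witten theory and Virasoro algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X$ be a projective variety with log-terminal singularities. Batyrev conjectured in 1997 that $X$ has a Gromov--Witten theory in all genera, governed by a Virasoro algebra whose central charge is the stringy Euler number $e_\st(X)$.

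We construct such a theory as a combination of cohomological field theories with rational multiplicities. We prove that, up to analytic continuation, rescaling and Givental transformations, it does not depend on the resolution of $X$. We also construct the Virasoro representation. Its central charge is $e_\st(X)$, its constant term is given by Batyrev's number $c_\st^{1,n-1}(X)$, and the Virasoro constraints follow from those for smooth varieties. The main step is a blow-up formula for Gromov--Witten theory in all genera, with no semisimplicity or positivity assumption.
\end{abstract}

\section{Introduction}

Let $Y$ be a smooth complex projective variety of dimension $n$, and let $Z_Y$ be the generating function of its descendant Gromov--Witten invariants of all genera. Eguchi, Hori and Xiong \cite{EHX}, with a correction by Katz, attached to $Y$ differential operators $L_m$ $(m\ge -1)$. They belong to a free field realization of the Virasoro algebra with central charge $c_n(Y)$ \cite{EJX}. The following statement was their conjecture. It is the main theorem of a recent preprint of Liu and Wang \cite{LiW}.

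\begin{theo}\label{vir}
One has $L_mZ_Y=0$ for all $m\ge -1$.
\end{theo}

The operator $L_0$ contains the constant $\frac1{24}\left(\frac{3-n}2c_n-c_1c_{n-1}\right)$, and the relation $[L_1,L_{-1}]=2L_0$ expresses the identity of Libgober and Wood \cite{LW}.

Now let $X$ be an $n$-dimensional projective variety with log-terminal singularities. Let $\rho:Y\to X$ be a projective resolution whose exceptional divisors $D_i$ $(i\in I)$ have simple normal crossings, and write $K_Y=\rho^*K_X+\sum a_iD_i$. For $J\subset I$ put
\[ D_J=\bigcap_{j\in J}D_j,\qquad c_J=\prod_{j\in J}\frac{-a_j}{a_j+1}, \]
where $D_\emptyset=Y$. The stringy $E$-function and the stringy Euler number are
\[ E_\st(X;u,v)=\sum_J E(D_J;u,v)\prod_{j\in J}\Big(\frac{uv-1}{(uv)^{a_j+1}-1}-1\Big),\quad e_\st(X)=\sum_Jc_J\,e(D_J). \]
Batyrev defined $c_\st^{1,n-1}(X)=\sum_Jc_J\,\rho^*c_1(X)\,c_{n-|J|-1}(D_J)$ and proved the following \cite[3.4, 3.8]{B}.

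\begin{theo}\label{bat}
\[ \frac{d^2}{dx^2}\Big(e^{-nx/2}E_\st(X;e^x,1)\Big)\Big|_{x=0}=\frac n{12}\,e_\st(X)+\frac16\,c_\st^{1,n-1}(X). \]
\end{theo}

On this evidence he conjectured \cite[\S4]{B} that $X$ has a Gromov--Witten theory in all genera with a Virasoro algebra of central charge $e_\st(X)$. The operators should be computable from the numbers $a_i$, the spaces $H^*(D_J)$ and the classes $c_1(D_J)$.

There are two obstacles. First, $e_\st(X)$ need not be an integer, and stringy Hodge numbers can be negative \cite{SU}. So the theory cannot in general have a finite-dimensional state space, and one has to allow rational multiplicities. Second, the theory should be an invariant of $X$. Already when $X$ is smooth and $\rho$ is a blow-up, this requires a comparison of the Gromov--Witten theories of $X$ and $Y$ in all genera.

The purpose of this paper is to overcome both obstacles. In Sections 2 and 3 we show that the theory of a smooth variety $Y$ splits, in all genera, into summands with local Frobenius algebras. We identify two summands if they are related by analytic continuation, rescaling and Givental transformations. Let $\G$ be the $\Q$-vector space with the resulting classes as a basis, and let $[Y]\in\G$ be the sum of the summands of $Y$ at a general point.

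\begin{theo}\label{main}
Let $X$ be an $n$-dimensional projective variety with log-terminal singularities.

{\rm (i)} The element $[X]_\st=\sum_Jc_J[D_J]\in\G$ does not depend on $\rho$. It is the same for $K$-equivalent varieties, and it equals $[Y]$ if $\rho$ is crepant.

{\rm (ii)} There is an explicit representation of the Virasoro algebra with central charge $e_\st(X)$, whose operators are computed from $a_i$, $H^*(D_J)$ and $c_1(D_J)$. The constant term of $L_0$ is
\[ \frac1{24}\Big(\frac{3-n}2\,e_\st(X)-c_\st^{1,n-1}(X)\Big). \]

{\rm (iii)} This representation contains a partition function $Z_\st$. It is a product of rational powers of the all-genus partition functions of varieties $D_J\times\P^k$ whose total class is $[X]_\st$. One has $L_mZ_\st=0$ for all $m\ge-1$.
\end{theo}

Part (i) rests on the following result.

\begin{theo}\label{blow}
Let $Y$ be a smooth projective variety, $C\subset Y$ a smooth subvariety of codimension $c\ge2$, and $N$ a vector bundle of rank $r$ on $Y$. Then
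\[ [{\rm Bl}_CY]=[Y]+(c-1)[C],\qquad [\P(N)]=r[Y]. \]
\end{theo}

\begin{coro}\label{cy}
Birational smooth projective varieties with nef canonical class, for instance birational Calabi--Yau manifolds, have equivalent Gromov--Witten theories in all genera, in the sense of \ref{equiv}.
\end{coro}

\begin{rem}
{\rm The stringy theory is virtual: we do not construct a moduli space of maps to $X$. The invariants of $X$ are the class $[X]_\st$, the central charge and the constant term; the representation itself depends on choices. Analytic continuation is non-archimedean, and it may pass through auxiliary theories. Theorem \ref{vir} is used only for the last sentence of \ref{main}(iii). The authors of \cite{LiW} state that they have not yet verified their machine-generated proof. Nothing else below depends on it.}
\end{rem}

In genus zero, \ref{blow} corresponds to the decomposition theorems of Iritani \cite{I2} and Iritani--Koto \cite{IK}. The idea of counting irreducible summands comes from the theory of atoms of Katzarkov, Kontsevich, Pantev and Yu \cite{KKPY}. In higher genus, semisimple theories are determined by Teleman's classification \cite{T}, and blow-up formulas under positivity conditions are proved in \cite{LY}. The Virasoro constraints have been lifted to toric bundles in \cite{CGT} and to projective bundles in \cite{OA}. We use the same $\C^*$-variety as Iritani, together with Givental's form of localization \cite{G}. The Fourier analysis of \cite{I2} is replaced by a splitting theorem (\ref{split}) and a count of winding numbers.

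\section{Cohomological field theories}

All rings are $\C$-algebras. Degrees on $\M_{g,n}$ are real degrees, and Koszul signs are suppressed.

\begin{dfn}
{\rm A {\bf theory} over a ring $A$ consists of a finitely generated projective supermodule $V$, an even nondegenerate supersymmetric form $\eta$, and even $S_n$-equivariant maps
\[ \Omega_{g,n}:V^{\otimes n}\to H^*(\M_{g,n})\otimes A\qquad(n\ge1,\ 2g-2+n>0). \]
We require the two gluing axioms of a cohomological field theory. We also require that the product defined by $\eta(xy,w)=\Omega_{0,3}(x,y,w)$ has a unit. No axiom for forgetting a point is imposed.}
\end{dfn}

The part $\Omega^0$ of degree zero is the topological field theory of the algebra $V$. In particular $\Omega^0_{g,n}(v_1,\dots,v_n)$ depends only on $v_1\cdots v_n$, and it equals $\eta(v_1\cdots v_n,1)$ if $g=0$.

\begin{dfn}
{\rm Let $\Theta$ be a theory on $(V,\eta)$. Let $R(z)\in{\rm Hom}(V',V)[[z]]$ be even with $R(0)$ invertible, and let $P(z,w)\in(V\otimes V)[[z,w]]$ be even and symmetric. The {\bf graph sum} of $\Theta$ with data $(R,P)$ is the usual sum over stable graphs $\Gamma$, weighted by $1/|{\rm Aut}\,\Gamma|$, with $\Theta$ at the vertices, $R(\psi)$ at the legs and $P(\psi,\psi')$ at the edges. It is a {\bf Givental transform} of $\Theta$ on $(V',\eta')$ if
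\begin{equation}\label{unit}
(z+w)P(z,w)=\eta^{-1}-(R(z)\otimes R(w))\,\eta'^{-1}.
\end{equation}}
\end{dfn}

Givental transforms of theories are theories, and these transformations can be composed and inverted \cite{G}, \cite[\S2]{PPZ}. The map $R(0)$ is an isomorphism of algebras.

\begin{prop}\label{auto}
If a graph sum of $\Theta$ is a theory on $(V',\eta')$, then it is a Givental transform of $\Theta$.
\end{prop}

\begin{pf}
Restrict the graph sum to a boundary divisor $\M_{0,a}\times\M_{0,b}$. By the excess intersection formula we get the graph sums on the two factors, joined by $\eta^{-1}-(\psi+\psi')P$. By the gluing axiom we get the same sums joined by $(R\otimes R)\eta'^{-1}$.

Suppose that the difference of these bivectors is nonzero, and let $\Delta(z,w)$ be its lowest homogeneous part. Put $R(0)^{-1}1$ at all legs except one on each factor. The lowest degree part of the difference of the two restrictions is then an arbitrary matrix coefficient of $\Delta(\psi,\psi')$. For large $a,b$ the monomials in $\psi,\psi'$ of this degree are independent. Hence $\Delta=0$, a contradiction.
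\end{pf}

\begin{theo}\label{split}
Let $\Omega$ be a theory, $1=e_1+e_2$ a decomposition into idempotents, and $V_i=e_iV$. Then $\Omega$ is, canonically, a Givental transform with $R(0)=1$ of a direct sum $\Theta_1\oplus\Theta_2$ of theories on $V_1$ and $V_2$. If a Givental transformation relates two direct sums and $R(0)$ respects the decompositions, then so does $R(z)$.
\end{theo}

\begin{pf}
Consider lists of vectors each lying in $V_1$ or $V_2$. Call a list {\em mixed} if both types occur. A theory is a direct sum exactly when it vanishes on mixed lists, and $\Omega^0$ does vanish on them.

Suppose that $\Omega$ vanishes on mixed lists in degrees less than $d$, where $d\geq1$. Let $\omega$ be its degree $d$ part on mixed lists, extended by zero to the other lists. The spaces $V_1,V_2$ are orthogonal. So when a mixed list is distributed over a separating boundary divisor, one of the two sides is mixed. Therefore $\omega$ restricts to such a divisor as
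\begin{equation}\label{cocycle}
\omega\otimes\Omega^0+\Omega^0\otimes\omega,
\end{equation}
contracted with $\eta^{-1}$. On the nonseparating divisor it restricts to $\omega_{g-1,n+2}(\dots,\eta^{-1})$.

{\em Step 1: genus zero.} There is nothing to prove for odd $d$, so let $d=2k$. Put $F=\int\omega_{0,k+3}$. Integrate $\omega_{0,k+4}$ over the linear equivalence between the boundary divisors of types $(12|34)$ and $(13|24)$. For mixed lists this gives
\begin{multline*}
F(v_1v_2,v_3,v_4,\dots)+F(v_1,v_2,v_3v_4,\dots)\\
=F(v_1v_3,v_2,v_4,\dots)+F(v_1,v_3,v_2v_4,\dots).
\end{multline*}
Let $x,x'\in V_1$ and $y,y'\in V_2$. The choices $(x,e_1,y,y')$ and $(x,e_1,x',y)$ yield
\[ F(x,y,y',\dots)=-F(x,e_1,yy',\dots),\qquad F(x,x',y,\dots)=F(xx',e_1,y,\dots). \]
Thus $F$ is determined by the bilinear form $b(x,y)=F(x,y,e_1,\dots,e_1)$.

Apply the transformation $R=\exp(rz^k)$, where $r^*=(-1)^{k+1}r$. It does not change $\Omega$ in degrees less than $d$. It adds $\eta(x,ry)$ to $b(x,y)$: every other new term, from a leg or an edge, has a vertex on which $\Omega^0$ is evaluated on a mixed list. There is a unique $r$ exchanging $V_1$ and $V_2$ which makes $b=0$.

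Now $\omega_{0,n}=0$ for $n\le k+3$. For larger $n$, induction and (\ref{cocycle}) show that $\omega_{0,n}$ vanishes on all boundary divisors. These generate the cohomology ring of $\M_{0,n}$, and $d$ is not the top degree. So $\omega_{0,n}=0$ by Poincar\'e duality.

{\em Step 2: positive genus.} Assume that $\omega$ vanishes in genera less than $g$. We prove by induction on $n\geq2$ that for every mixed list $v_1,\dots,v_n$ and every $N\ge0$ the class
\[ \alpha_N=\omega_{g,n+N}(v_1,\dots,v_n,e_1,\dots,e_1) \]
is zero. We may assume $v_1\in V_1$ and $v_2\in V_2$.

By (\ref{cocycle}) and the two inductive hypotheses, $\alpha_N$ vanishes on a boundary divisor unless that divisor has a rational tail containing at most one of the first $n$ points. On a divisor of the latter kind, $\alpha_N$ is pulled back from the genus $g$ factor, and the insertions on the tail are multiplied together.

Let $\mathcal Z$ be the $N$-th fibre power of the universal curve $\pi:\mathcal C\to\M_{g,n}$, and let $q:\M_{g,n+N}\to\mathcal Z$ be the natural surjection. We claim that $\alpha_N=q^*\alpha$ for some $\alpha\in H^d(\mathcal Z)$. By Deligne's theory of weights \cite[\S8.2]{D1}, it suffices to show that $f^*\alpha_N=f'^*\alpha_N$ for any two maps $f,f'$ from a smooth connected projective variety with $qf=qf'$.

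If the image of $qf$ lies over the boundary of $\M_{g,n}$, both pullbacks vanish. Otherwise its general point is a smooth curve with $n+N$ points, some of which may coincide. Then $f$ and $f'$ map to the closed stratum in which each group of coinciding points lies on its own rational tail. They induce the same map to the genus $g$ factor of this stratum, and $\alpha_N$ is pulled back from that factor. The claim follows.

Let $p_j:\mathcal Z\to\mathcal Z$ be the retraction that moves the $j$-th extra point to the second marking. The class $\alpha_N$ vanishes on the divisor where these two points collide, because $e_1v_2=0$. This divisor surjects onto $p_j(\mathcal Z)$, so $p_j^*\alpha$ has weight less than $d$. Hence $\alpha'=\prod_j(1-p_j^*)\alpha$ also satisfies $q^*\alpha'=\alpha_N$.

The second marking splits $R\pi_*\C$ as $\C\oplus\mathcal K$, with $\mathcal K$ in positive degrees. By the K\"unneth formula $\alpha'\in H^d(\M_{g,n},\mathcal K^{\otimes N})$, and this group is zero for $N>d$. Finally, $\alpha_N$ restricts to $\alpha_{N-1}$ on the divisor where an extra point collides with the first marking. So all $\alpha_N$ vanish.

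The transformations of Step 1 for $k=1,2,\dots$ converge $z$-adically, which proves the first assertion. For the second, compose with block diagonal transformations to reduce to $R=1+rz^k+\cdots$, where $r$ exchanges $V_1$ and $V_2$. The computation of $b$ in Step 1 then gives $r=0$.
\end{pf}

Step 2 is modelled on the contractibility of the Ran space of a curve \cite{BD}.

\section{The class $[Y]$}

Let $\K$ be the completed algebraic closure of $\C((\varpi))$, with the absolute value trivial on $\C$. Families will be parametrized by smooth rigid analytic spaces over $\K$.

For invertible scalars $c,s$, the {\bf rescaling} of a theory replaces $\eta$ by $c\eta$ and multiplies the degree $d$ part of $\Omega_{g,n}$ by $c^{1-g}s^d$. It does not change the algebra. For $\phi(z)\in V^\ev[[z]]$ put
\[ (\phi\cdot\Omega)_{g,n}=\pi_*\,\Omega_{g,n+1}(\dots,\phi(\psi_{n+1})). \]
Then $\Omega+\eps\,\phi\cdot\Omega$ is a theory over $A[\eps]/(\eps^2)$.

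\begin{dfn}\label{equiv}
{\rm An analytic family of theories is {\bf isomonodromic} if locally, for each vector field $\xi$, there is $\phi$ with the following property: $\Omega+\eps\,\xi(\Omega)$ is obtained from $\Omega+\eps\,\phi\cdot\Omega$ by a Givental transformation and a rescaling, both trivial modulo $\eps$. We call $\phi$ a {\bf tail} of $\xi$.

Theories over $\K$ are {\bf equivalent} if they are joined by a chain of Givental transformations, rescalings and connected isomonodromic families. We denote by $\G$ the $\Q$-vector space freely generated by the equivalence classes of theories with local algebra.}
\end{dfn}

By \ref{split}, a theory $\Omega$ over $\K$ has one summand for each primitive idempotent, unique up to a Givental transformation. Let $\nu(\Omega)$ be the number of these summands and $\langle\Omega\rangle\in\G$ the sum of their classes. Both are additive in direct sums and invariant under Givental transformations and rescalings.

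\begin{prop}\label{summand}
The summand of an isomonodromic family along an analytic idempotent is isomonodromic.
\end{prop}

\begin{pf}
Write $\Omega$ as a graph sum of $\Theta=\Theta_1\oplus\Theta_2$, and let $\phi$ be a tail of $\xi$. In $\phi\cdot\Omega$ the forgotten leg lies on some vertex. Suppose that this vertex remains stable. For its other half-edges $h$ use
$\psi_h^a=\pi^*\psi_h^a+\delta_h\,\pi^*\psi_h^{a-1}$, where $\delta_h$ is the divisor of the section $h$. The contribution becomes $(R\phi)\cdot\Theta$ plus terms in which the insertion at one half-edge is changed. If the vertex becomes unstable, it is absorbed into a leg or an edge.

Hence $\Omega+\eps\,\phi\cdot\Omega$ is a graph sum of $\Theta+\eps\,(R\phi)\cdot\Theta$, with the original data modulo $\eps$. By \ref{auto} it is a Givental transform. Therefore $\Theta+\eps\,\xi(\Theta)$ is obtained from $\Theta+\eps\,(R\phi)\cdot\Theta$ by a Givental transformation and a rescaling that are trivial modulo $\eps$. Both theories are direct sums. The constant term of the transformation respects the decompositions, since idempotents lift uniquely. Now apply the second part of \ref{split}.
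\end{pf}

The number $\nu$ is the rank of the trace form of $V^\ev$. For a family over a connected base $B$, let $B^\circ$ be the Zariski open subset where this rank is maximal. It is connected, and the primitive idempotents form a finite \'etale cover of it. Applying \ref{summand} on the components of this cover, we obtain:

\begin{coro}\label{const}
In a connected isomonodromic family, $\langle\Omega_b\rangle$ is the same for all $b\in B^\circ$.
\end{coro}

\begin{prop}\label{slice}
Consider an isomonodromic family over a connected base $B=B'\times U$, where $U$ is a polydisc. Assume that the coordinate vector fields of $U$ have tails whose constant terms span $V^\ev$ at every point. Then every slice $\{b'\}\times U$ meets $B^\circ$.
\end{prop}

\begin{pf}
Let $\mathcal I\ne0$ be the ideal of minors of the trace form which defines $B\setminus B^\circ$. Suppose that $\xi$ has a tail $\phi_1z+\cdots$ without constant term. The corresponding first order deformation of the algebra has product $(1+\eps\phi_1)xy$, up to isomorphism. It is therefore isomorphic to the trivial deformation, and $\xi(\mathcal I)\subset\mathcal I$.

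By assumption, each coordinate vector field of $B'$ can be corrected locally by a vector field along $U$ so as to have such a tail. If $\mathcal I$ vanished on a slice, these vector fields would force it to vanish there to all orders. This would give $\mathcal I=0$.
\end{pf}

\begin{dfn}
{\rm Let $Y$ be smooth, connected and projective. Let $B_Y$ be the space of pairs $(Q,\tau)$, where $Q:N_1(Y)\to\K^*$ is a character with $-\log|Q|$ ample, and $\tau\in H^\ev(Y,\K)$ has coordinates of absolute value less than $1$. Put
\[ \Omega^Y_{g,n}(v_1,\dots,v_n)=\sum_{\beta,k}\frac{Q^\beta}{k!}\,p_*\Big(\prod_{i\le n}\ev_i^*v_i\prod_{i>n}\ev_i^*\tau\cap[\M_{g,n+k}(Y,\beta)]^{\rm vir}\Big), \]
where $p$ is the stabilization map to $\M_{g,n}$. We define $[Y]=\langle\Omega^Y_b\rangle$ and $\nu(Y)=\nu(\Omega^Y_b)$ for $b\in B_Y^\circ$, and extend $[Y]$ additively to disconnected $Y$.}
\end{dfn}

The series converges because its coefficients lie in $\C$. The space $B_Y$ is connected. The family is isomonodromic with constant tails, by its definition and the divisor equation. So $[Y]$ is well defined, and by \ref{slice} it can be computed with any fixed $Q$ and general $\tau$.

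\section{Torus actions and blow-ups}

Let $F$ be smooth, connected and projective, and let $N=\bigoplus_{w\ne0}N_w$ be a graded vector bundle on $F$. Fix $Q$ as above and $\lambda\in\K$ with $|\lambda|=1$. For $|s|\le1$ consider the multiplicative class
\[ {\bf c}_s(N)=\prod_w(w\lambda)^{-{\rm rk}\,N_w}\exp\Big(s\sum_{k\ge1}(-1)^k(k-1)!\,(w\lambda)^{-k}{\rm ch}_k(N_w)\Big). \]
For $s=1$ it is the inverse of the equivariant Euler class.

Let $T(z)\in H^\ev(F,\K)[[z]]$ have coefficients bounded by a constant less than $1$. In the formula for $\Omega^F$, multiply the virtual class by ${\bf c}_s(R\pi_*f^*N)$ and replace $\tau$ by $T(\psi)$, where $\psi$ is the descendant class on the space of maps. Denote the result by $\Theta^{s,T}$. By the splitting axiom it is a theory with pairing $\int_Fxy\,{\bf c}_s(N)$. Its algebra is a small deformation of $H^*(F)$, and so it has a unit.

\begin{prop}\label{twist}
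{\rm (i)} A descendant insertion $v(\psi)$ with bounded coefficients at one of the first $n$ points can be replaced by an insertion $\bar v(\bar\psi)$, where $\bar\psi$ is pulled back from $\M_{g,n}$. The linear map $v\mapsto\bar v$ does not depend on $g,n$, and it is the identity modulo $(Q,T)$.

{\rm (ii)} When $s$ and $T$ vary analytically, the theories $\Theta^{s,T}$ form an isomonodromic family. A vector field $\xi$ with $\xi(s)=0$ has tail $\overline{\xi(T)}$.
\end{prop}

\begin{pf}
(i) This is the ancestor--descendant relation of Kontsevich and Manin \cite[Appendix 2]{CG}. The class $\psi_i-\bar\psi_i$ is the virtual divisor of maps in which the $i$-th point lies on a rational tree whose other markings carry $T$. Hence the insertion $\psi\,v(\psi)$ equals $\bar\psi$ times the insertion $v(\psi)$, plus the primary insertion dual to the genus zero two-point series of $v(\psi)$. Iterate this. The sums converge because $\psi$ is nilpotent on each moduli space.

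(ii) Varying $T$ adds one point with the insertion $\xi(T)$, and (i) applies. Varying $s$ inserts a combination of the classes ${\rm ch}_k(R\pi_*f^*N_w)$. By the Grothendieck--Riemann--Roch formula \cite[Appendix 1]{CG}, such a class is a sum of descendant insertions at a new point, at the old points, and at the two branches of a node.

A node may cut off a rational tree containing none of the first $n$ points, or one of them; otherwise it lies over a node of the stabilized curve. Using (i), we find that every term is a tail, a change of one leg, or a single edge. So the first order deformation is a graph sum of $\Theta+\eps\,\phi\cdot\Theta$ for some $\phi$, and \ref{auto} finishes the proof.
\end{pf}

Now let $\C^*$ act on a smooth connected projective variety $W$. Choose a homogeneous basis $\gamma_a$ of $H^\ev_{\C^*}(W)$ over $\C[\lambda]$, and write $\tau=\sum\tau^a\gamma_a$ with $|\tau^a|<1$. The equivariant theory $\Omega^W$ is a series in $Q,\tau$ with coefficients in $\C[\lambda]$. For fixed $(Q,\tau)$ it is therefore a family over the disc ${\mathbb D}=\{|\lambda|\le1\}$.

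This family is isomonodromic for $\lambda\ne0$. Indeed, by the dimension and divisor equations, $\lambda\partial_\lambda\Omega^W$ is the sum of a grading operator at the legs, an infinitesimal rescaling, and $\phi\cdot\Omega^W$ with
\[ \phi=-c_1^{\C^*}(W)-\sum_a(1-\deg_\C\gamma_a)\,\tau^a\gamma_a . \]

\begin{prop}\label{loc}
Over the circle $|\lambda|=1$, the theory $\Omega^W$ is a Givental transform of $\bigoplus_F\Theta_F$. Here $F$ runs over the fixed components, and $\Theta_F=\Theta^{1,T_F}$ is formed with the normal bundle of $F$. All data are series in $Q,\tau$ over $\C[\lambda^{\pm1}]$. One has $T_F\equiv\tau|_F$ modulo $Q$, and $R(0)$ is the restriction map modulo $(Q,\tau)$.
\end{prop}

\begin{pf}
We apply virtual localization \cite{GP}, following \cite{G,CGT}. A finite cover of $\C^*$ acts on the source of a fixed stable map. It acts trivially on each component which survives in $\M_{g,n}$. Call a {\em vertex} a maximal connected subcurve with trivial action which contains such a component. A vertex maps to some $F$.

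The rest of the curve consists of rational trees. Each tree is attached to a vertex at one point and contains none of the first $n$ markings, or is attached at one point and contains one of them, or is attached at two points. At a point of attachment the cotangent line of the tree has nonzero weight. This condition is open and closed in the fixed locus of the space of genus zero maps. It also shows that the node cannot be smoothed inside the fixed locus.

By the normalization sequence, the fixed obstruction theory is that of the fibre product of vertices and trees over the components $F$. The moving part contributes ${\bf c}_1(R\pi_*f^*N_F)$ at a vertex, the localization contribution of each tree, and the factor $e(N_F)/(-\psi_{\rm tree}-\psi)$ at each point of attachment. Expand the last factor in the descendant class $\psi$ of the vertex.

The sum of the trees of the first kind, together with $\tau|_F$, is a series $T_F(\psi)$. The trees of the second kind, together with restriction to $F$, give a leg insertion. Those of the third kind give an edge insertion. Every tree has nonzero degree. By \ref{twist}(i), $\Omega^W$ is thus a graph sum of $\bigoplus\Theta_F$ with $R(0)$ as stated. This map is invertible by the localization theorem, so \ref{auto} applies.
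\end{pf}

\begin{coro}\label{gen}
Fix $Q$ and $\lambda$ with $|\lambda|=1$. Then $\nu(\Theta_F)\le\nu(F)$ for all $\tau$. For $\tau$ in a dense Zariski open set, equality holds and $\langle\Theta_F\rangle=[F]$.
\end{coro}

\begin{pf}
Consider the family $\Theta^{s,T}$ over the connected space of pairs $(s,\tau)$, where $T=\tau|_F+s(T_F-\tau|_F)$. By \ref{twist} it satisfies the hypothesis of \ref{slice}. The slice $s=1$ is $\Theta_F$. The slice $s=0$ is a rescaling of $\Omega^F$ at the point $(Q',\tau|_F)$, where $Q'^\beta=Q^\beta\prod_w(w\lambda)^{-c_1(N_w)\cdot\beta}$. The classes $\tau|_F$ fill the whole polydisc. Now use \ref{slice} and \ref{const}.
\end{pf}

We need one more known result. Suppose that the source $F_1$ and the sink $F_2$ of the action have codimensions $r_1,r_2$, and that all their normal weights are $\pm1$. Let $\delta$ be the class of a general orbit closure.

\begin{prop}[{\cite[\S3]{I1}, \cite[\S2]{I2}}]\label{seidel}
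The Seidel elements $S_1,S_2$ of the action and of its inverse belong to $H^\ev_{\C^*}(W)[[Q,\tau]]$. The element $S_i$ is homogeneous of complex degree $r_i$, and modulo $(Q,\tau)$ it is the equivariant class of $F_i$. In the algebra of $\Omega^W$ one has $S_1S_2=Q^\delta$.
\end{prop}

Here $\deg\lambda=1$, $\deg Q^\beta=c_1(W)\cdot\beta$ and $\deg\tau^a=1-\deg_\C\gamma_a$.

\medskip
\noindent{\em Proof of Theorem \ref{blow}.} We may assume that $Y$ and $C$ are connected. We use two varieties.

(a) $W=\P(N\oplus\mathcal O)$, with fixed components $F_1=\P(N)$ and $F_2=Y$. Here $r_1=1$ and $r_2=r$.

(b) $W={\rm Bl}_{C\times0}(Y\times\P^1)$, with fixed components $F_1={\rm Bl}_CY$, $F_2=Y$ and $C$. Here $r_1=r_2=1$.

{\em Step 1: eigenvalues of $S_1$.} Over $|\lambda|=1$, Proposition \ref{loc} decomposes the algebra into factors indexed by the fixed components. We show that, for suitable $(Q,\tau)$, there are constants $\kappa_F\in\K^*$ and integers $w_F$ such that every eigenvalue $\sigma$ of $S_1$ on the factor $F$ satisfies
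\begin{equation}\label{wind}
|\sigma/(\kappa_F\lambda^{w_F})-1|<1 .
\end{equation}
Modulo $(Q,\tau)$, the element $S_i$ acts on $H^*(F_i)$ as $\pm\lambda^{r_i}$ plus a nilpotent operator. Since $S_1=Q^\delta S_2^{-1}$, we get (\ref{wind}) with $w_{F_1}=r_1$ and $w_{F_2}=-r_2$.

It remains to treat $C$ in case (b). The curve classes contracted by $W\to Y$ are generated by the class $a$ of a line in a fibre of the exceptional divisor and by $b=\delta-a$. Their degrees are $c$ and $2-c$. Set $\tau=0$, and set $Q^\beta=0$ for all classes that are not contracted. We are then working over $\Lambda=\C[\lambda^{\pm1}][[Q^a,Q^b]]$.

No curve in $C$ is contracted, so only constant maps contribute to $\Theta_C$. Its product is the cup product multiplied by an invertible class. Therefore $S_1$ and $S_2$ each have a single eigenvalue on this factor, say $\sigma_1,\sigma_2\in\Lambda$. We have $\sigma_1\sigma_2=Q^aQ^b$. Neither has a constant term, because $C$ is disjoint from $F_1$ and $F_2$. Since $Q^a$ and $Q^b$ are prime elements, $\sigma_1$ is a unit multiple of one of them. As $\sigma_1$ has degree $1$, its leading term is a nonzero multiple of $Q^a\lambda^{1-c}$ or of $Q^b\lambda^{c-1}$.

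Now take any admissible $Q$, and replace $Q^\beta$ by $Q^\beta\varpi^{lH\cdot\beta}$, where $H$ is the pullback of an ample divisor on $Y$. Take $|\tau^a|<|\varpi|^l$. As $l\to\infty$, the characteristic polynomial of $S_1$ on the factor $C$ tends to a power of $x-\sigma_1$, uniformly on the circle. So for large $l$ we obtain (\ref{wind}) with $w_C=\pm(c-1)$.

In both cases we choose $\tau$ so that the second assertion of \ref{gen} also holds at $\lambda=1$ for every $F$.

{\em Step 2: the spectral curves.} The even algebra of $\Omega^W$ is finite and free over $\mathcal O({\mathbb D})$. Let $\Sigma_i$ be the normalizations of the irreducible components of its reduced spectrum. They are connected curves, finite over $\mathbb D$. Over ${\mathbb D}^\circ$ they form the \'etale cover of primitive idempotents. By \ref{gen} we have $\nu\le\sum\nu(F)$ on the circle, with equality at $\lambda=1$. Hence $1\in{\mathbb D}^\circ$.

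The part of $\Sigma_i$ over ${\mathbb D}^\circ\setminus\{0\}$ is connected. By \ref{summand}, all summands which it parametrizes have the same class $\alpha_i\in\G$. Over the circle, $\Sigma_i$ is a disjoint union of pieces indexed by the fixed components. Let $n_{i,F}$ be their degrees. Looking at $\lambda=1$, we find from \ref{loc} and \ref{gen} that
\begin{equation}\label{count}
[F]=\sum_in_{i,F}\,\alpha_i .
\end{equation}

{\em Step 3: winding numbers.} By \ref{seidel}, $S_1$ defines an invertible function on the whole curve $\Sigma_i$. Its norm is a unit of $\mathcal O({\mathbb D})$, so it has the form $\kappa(1+h)$ with $\kappa$ constant and $|h|<1$. On the circle, (\ref{wind}) shows that the same norm equals $\kappa'\lambda^{m}(1+h')$ with $|h'|<1$ and $m=\sum_Fw_Fn_{i,F}$. Comparing the reductions to the residue field $\C$, we get $m=0$. Together with (\ref{count}) this gives
\[ \sum_Fw_F[F]=0 . \]
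In case (a) this is $[\P(N)]=r[Y]$. In case (b) it is $[{\rm Bl}_CY]=[Y]-w_C[C]$. The dimension of the state space is a linear function on $\G$, and $\dim H^*({\rm Bl}_CY)>\dim H^*(Y)$. Hence $w_C=1-c$. \hfill$\Box$

\section{The class $[X]_\st$}

\begin{prop}\label{k0}
The map $Y\mapsto[Y]$ extends to an additive map $K_0({\rm Var}_\C)\to\G$. It satisfies $[Z\times{\mathbb A}^1]=[Z]$ for every variety $Z$.
\end{prop}

\begin{pf}
If $E$ is the exceptional divisor of ${\rm Bl}_CY$, then \ref{blow} gives $[{\rm Bl}_CY]-[E]=[Y]-[C]$. By Bittner's theorem \cite{Bi}, these relations present the Grothendieck group in terms of smooth projective varieties. The last assertion holds on these generators, since $[Y\times\P^1]=2[Y]$.
\end{pf}

\noindent{\em Proof of Theorem \ref{main}(i).} Put $A_j=a_j+1$ and $D_J^\circ=D_J\setminus\bigcup_{i\notin J}D_i$. By \ref{k0},
\begin{equation}\label{open}
\sum_Jc_J[D_J]=\sum_J[D_J^\circ]\prod_{j\in J}A_j^{-1}.
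\end{equation}
Adding a component with $a_j=0$ does not change this sum. By weak factorization \cite{AKMW}, it suffices to check its invariance under the blow-up of a smooth connected centre $C$ having normal crossings with $\bigcup D_i$. The check is the same as for stringy Chern classes \cite{A}.

Let $C$ have codimension $c$ and lie in exactly the divisors $D_j$ with $j\in K$. The new divisor has $A_0=c-|K|+\sum_{j\in K}A_j$. Over $C\cap D_J^\circ$ the blow-up is a Zariski locally trivial $\P^{c-1}$-bundle. The strict transforms of the $D_j$ $(j\in K)$ cut out independent hyperplanes in its fibres.

By \ref{k0}, strata with a factor $\C^*$ contribute zero. There remain the intersection of all the hyperplanes, which counts $c-|K|$ times, and one affine space for each $j\in K$. So the preimage of $C\cap D^\circ_J$ contributes
\[ [C\cap D_J^\circ]\cdot\frac{c-|K|+\sum_{j\in K}A_j}{A_0}\prod_{j\in J}A_j^{-1} \]
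to (\ref{open}). This equals the contribution of $C\cap D_J^\circ$ itself.

Two $K$-equivalent varieties have a common resolution with the same numbers $a_i$. If $\rho$ is crepant, then $c_J=0$ for $J\ne\emptyset$. This proves the remaining assertions. \hfill$\Box$

\medskip
\noindent{\em Proof of Corollary \ref{cy}.} If $K_Y$ is nef, then all $Q^\beta$ and all $\tau^a$ which occur in the product have degree at most zero. So $H^{>0}(Y)$ is a nilpotent ideal, and $[Y]$ is the class of the whole theory $\Omega^Y$. Birational varieties with nef canonical class are $K$-equivalent. Now apply \ref{main}(i). \hfill$\Box$

\section{Virasoro algebra}

We use the conventions of \cite{Ge,LiW}. Let $Y$ be smooth and projective of dimension $n$, and let $\mu$ act on $H^{p,q}(Y)$ by $p-n/2$. On $H^*(Y)[z^{\pm1}]$ put
\[ \mathcal D=z\big(z\partial_z+\mu+\tfrac12\big)+c_1(Y),\qquad \ell_m=z^{-1}\mathcal D^{m+1}. \]
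These operators are infinitesimally symplectic. Their normally ordered quantizations $\hat\ell_m$ are differential operators of order at most two in the descendant variables $t$. One sets
\[ L_m=\hat\ell_m+\delta_{m,0}\,h(Y),\qquad h(Y)=\tfrac14\,\str\big(\tfrac14-\mu^2\big). \]
By \cite{LW}, $h(Y)$ is the constant mentioned in the introduction. The $L_m$ with $m\ge-1$ are always defined. For $m\le-2$ one needs $\mathcal D^{-1}$, so we recall the computation of \cite{EJX} in a case where this inverse exists.

\begin{prop}\label{full}
If $n$ is even, the $L_m$ are defined for all $m\in\Z$, and
\[ [L_m,L_{m'}]=(m-m')L_{m+m'}+e(Y)\,\frac{m^3-m}{12}\,\delta_{m+m',0}. \]
\end{prop}

\begin{pf}
The operator $\mu+\frac12$ has no integral eigenvalue, and $c_1(Y)$ raises $\mu$ by one. Hence $\mathcal D$ is invertible. The relation $[z^{-1},\mathcal D]=1$ gives the Witt relations for all $\ell_m$.

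The cocycle of the quantization is a supertrace. It vanishes unless $m+m'=0$, by homogeneity, and the terms containing $c_1(Y)$ do not contribute to it. Without these terms, $\ell_{-m}\ell_m$ acts on $z^kH^*(Y)$ by $(k+\mu+\frac12)(k+m+\mu+\frac12)$. So for $m>0$ the cocycle equals
\[ -\frac12\,\str\sum_{k=-m}^{-1}\big(k+\mu+\tfrac12\big)\big(k+m+\mu+\tfrac12\big)=2m\,h(Y)+e(Y)\,\frac{m^3-m}{12}. \]
\end{pf}

Next we define rational tensor powers of this representation, by interpolation in the manner of Deligne \cite{D2}. Fix a point $Q$ as in Section 3. Let $\mathcal F$ be the algebra of formal power series in $t$ over $\K((\hbar))$. The operators $Z_Y^{-1}L_mZ_Y$ act on $\mathcal F$.

Write $p(f)$ for the generator of the symmetric algebra ${\rm Sym}(\mathcal F)$ given by $f\in\mathcal F$. For an operator $D$ of order at most two on $\mathcal F$, put
\[ D'=D-D(1),\qquad \Gamma(f,g)=D'(fg)-fD'(g)-D'(f)g. \]
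Define an operator $D^\natural$ on ${\rm Sym}(\mathcal F)$ by
\begin{multline*}
D^\natural\prod_jp(f_j)=p(D(1))\prod_jp(f_j)+\sum_ip(D'f_i)\prod_{j\ne i}p(f_j)\\
+\sum_{i<k}p(\Gamma(f_i,f_k))\prod_{j\ne i,k}p(f_j).
\end{multline*}
It commutes with multiplication by $p(1)$.

\begin{dfn}
{\rm For $x\in\Q$ let $\mathcal F_Y^{\,x}={\rm Sym}(\mathcal F)/(p(1)-x)$, with $L_m$ acting by $(Z_Y^{-1}L_mZ_Y)^\natural$. We denote the element $1$ by $Z_Y^{[x]}$.}
\end{dfn}

\begin{prop}\label{power}
The operators $L_m$ $(m\geq-1)$ on $\mathcal F_Y^{\,x}$ satisfy the Virasoro relations, and the constant term of $L_0$ is $x\,h(Y)$. If $\dim Y$ is even, all $L_m$ act, with central charge $x\,e(Y)$. If $L_mZ_Y=0$, then $L_mZ_Y^{[x]}=0$.
\end{prop}

\begin{pf}
For $N\ge1$, map ${\rm Sym}(\mathcal F)$ to $\mathcal F^{\otimes N}$ by sending $p(f)$ to the sum of the $N$ copies of $f$. By the Leibniz rule this map intertwines $D^\natural$ with the sum of the $N$ copies of $D$.

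These maps are jointly injective. Indeed, let $\mathcal F_+$ be the ideal of series without constant term. Then ${\rm Sym}^{\le d}(\mathcal F_+)$ injects for $N\ge d$, while $p(1)$ takes the infinitely many values $N$.

Hence $[D_1^\natural,D_2^\natural]=[D_1,D_2]^\natural$ whenever $[D_1,D_2]$ has order at most two. A scalar operator $\kappa$ acts as $\kappa\,p(1)=\kappa x$. Finally $L_mZ_Y^{[x]}=p(Z_Y^{-1}L_mZ_Y)$.
\end{pf}

For a positive integer $x$, the map in this proof sends $\mathcal F_Y^{\,x}$ to the Fock space of $x$ disjoint copies of $Y$. There $Z_Y^{[x]}$ corresponds to the usual partition function.

\begin{dfn}\label{pres}
{\rm With $X$ and $\rho$ as in the introduction, a {\bf presentation} is a finite set of rational numbers $x_{J,k}$ $(J\subset I,\ k\ge0)$ such that for every $J$
\[ \sum_k(k+1)\,x_{J,k}=c_J,\qquad\sum_k k(k+1)(k+2)\,x_{J,k}=-c_J\sum_{j\in J}(2a_j+1). \]
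The {\bf stringy Fock space} and {\bf stringy partition function} are
\[ \mathcal F_\st=\bigotimes_{J,k}\mathcal F_{D_J\times\P^k}^{\,x_{J,k}},\qquad Z_\st=\bigotimes_{J,k}Z_{D_J\times\P^k}^{[x_{J,k}]}, \]
with one factor for each connected component of $D_J$. The operator $L_m$ acts as the sum of its actions on the factors.}
\end{dfn}

For each $J$ the two equations have a unique solution supported on any two given values of $k$. If $\rho$ is crepant, one may take $x_{\emptyset,0}=1$ and all other numbers zero, which recovers $Z_Y$.

\medskip
\noindent{\em Proof of Theorem \ref{main}(ii), (iii).} For each $J$ use the two smallest values of $k$ for which $\dim D_J+k$ is even. By \ref{power} the whole Virasoro algebra acts on $\mathcal F_\st$. The operators for $D_J\times\P^k$ are determined by $H^*(D_J)$ and $c_1(D_J)$, and the numbers $x_{J,k}$ by the $a_i$ and $\dim D_J$. The central charge is
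\[ \sum_{J,k}x_{J,k}(k+1)\,e(D_J)=\sum_Jc_J\,e(D_J)=e_\st(X). \]

We compute the constant term. The eigenvalues of $\mu$ on $H^*(\P^k)$ have mean $0$ and variance $k(k+2)/12$. So the second equation of \ref{pres} gives
\begin{equation}\label{var}
\sum_{J,k}x_{J,k}\,\str(\mu^2|D_J\times\P^k)=\sum_Jc_J\Big(\str(\mu^2|D_J)-\frac{e(D_J)}{12}\sum_{j\in J}(2a_j+1)\Big).
\end{equation}
On the other hand,
\[ e^{-x/2}\Big(\frac{e^x-1}{e^{(a+1)x}-1}-1\Big)=\frac{-a}{a+1}\Big(1-\frac{2a+1}{24}\,x^2+O(x^4)\Big). \]
Thus the right hand side of (\ref{var}) is the left hand side of \ref{bat}. The constant term of $L_0$ is therefore
\[ \frac14\Big(\frac{e_\st(X)}4-\frac n{12}\,e_\st(X)-\frac16\,c_\st^{1,n-1}(X)\Big)=\frac1{24}\Big(\frac{3-n}2\,e_\st(X)-c_\st^{1,n-1}(X)\Big). \]

By \ref{blow} and the first equation of \ref{pres},
\[ \sum_{J,k}x_{J,k}[D_J\times\P^k]=\sum_Jc_J[D_J]=[X]_\st . \]
Finally, \ref{vir} and \ref{power} give $L_mZ_\st=0$ for $m\ge-1$. \hfill$\Box$

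\end{document}
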